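\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb}

\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BF}{\mathbb F}
\newcommand{\FP}{\operatorname{FP}}
\newcommand{\F}{\operatorname{F}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathcal K}

\title[Nilpotent-by-abelian groups of type $\F_m$]{Nilpotent-by-abelian groups of type $\F_m$ and centralisers of finite subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a tameness condition under which a nilpotent-by-abelian group, of any rank, is of type $\F_m$. In class $c$ it is enough that the abelianisation of the nilpotent part is $((m-1)c+1)$-tame, and this number is best possible. Two conjectures of Kochloukova, Mart\'inez-P\'erez and Nucinkis follow. So does the fact that every finitely generated soluble linear group embeds in a soluble linear group of type $\F_m$.
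\end{abstract}

\maketitle

\section{Introduction}

\noindent
We study higher finiteness properties of extensions
\begin{equation}\label{ext}
1\to N\to G\to Q\to 1,
\end{equation}
where $Q$ is a finitely generated abelian group and $N$ is nilpotent of class $c$. Up to finite index, these include all finitely generated soluble groups that are linear or of finite Pr\"ufer rank. Throughout we write
$$A_i=\gamma_i(N)/\gamma_{i+1}(N),\qquad D=A_1\oplus\dots\oplus A_c .$$
For a finitely generated $\Z Q$-module $M$, let $\Delta(M)$ consist of $0$ and the characters representing points of the Bieri--Strebel complement $\Sigma^c_M(Q)$. The module $M$ is \emph{$m$-tame} if $m$ elements of $\Delta(M)$ can sum to $0$ only when they are all $0$. Our starting point is the following theorem of J.~Groves.

\begin{theorem}\cite[Thm.~B]{groves}\label{groves}
If $D$ is a finitely generated $\Z Q$-module and $\Delta(A_1)\cap-\Delta(D)=\{0\}$, then $G$ is finitely presented.
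\end{theorem}

\noindent
Kochloukova, Mart\'inez-P\'erez and Nucinkis \cite{kmn} used this result in their study of centralisers of finite subgroups in soluble groups of type $\FP_n$. To go beyond finite presentability they needed a version of it in higher degrees. They conjectured that $G$ is of type $\FP_m$ whenever $D$ is finitely generated and $m$-tame \cite[Conj.~5.10]{kmn}. We prove a stronger statement, whose hypothesis for $m=2$ is that of Groves. We write $k\Delta$ for the set of sums of $k$ elements of $\Delta$.

\begin{theorem}\label{main}
Let $m\geq1$. Suppose that $D$ is a finitely generated $\Z Q$-module and that the following condition holds.
\begin{itemize}
\item[$(T_m)$] If $\chi_1+\dots+\chi_m=0$ with $\chi_1\in\Delta(A_1)$ and $\chi_2,\dots,\chi_m\in\Delta(D)$, then every $\chi_i$ is $0$.
\end{itemize}
Then $G$ is of type $\F_m$. Moreover $[\chi]\in\Sigma^m(G,\Z)$ for every character $\chi$ of $Q$ outside $\Delta(A_1)+(m-1)\Delta(D)$.
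\end{theorem}

\begin{corollary}\label{cor}
The group $G$ is of type $\F_m$ in each of the following cases:
\begin{itemize}
\item[(i)] $D$ is finitely generated and $m$-tame;
\item[(ii)] $N/N'$ is finitely generated and $((m-1)c+1)$-tame.
\end{itemize}
\end{corollary}

\noindent
There is no assumption on rank, torsion or splitting. Part (i) is the conjecture just mentioned. Part (ii) extends the bound $c+1$ of \cite[Cor.~C]{groves} to all degrees. In section \ref{sharp} we show that it cannot be improved for any $m\geq2$ and $c\geq 1$. Condition $(T_m)$ is not necessary in general, as the groups of Abels and Brown \cite{abelsbrown} show, and we do not obtain a criterion for all extensions \eqref{ext}.

When $c=1$ the theorem is the implication from tameness to type $\FP_m$ in the conjecture of Bieri and Groves \cite{bg82}. Published cases of this implication include $m=2$ \cite{bs80}, finite Pr\"ufer rank \cite{aberg}, modules of finite exponent and Krull dimension one \cite{koch}, and split extensions with $m=3$ \cite{bh}. For the invariants $\Sigma^m$ in finite rank see \cite{meinert}. The abelian case is proved here as part of the induction, but our subject is higher class. There, for $m\geq3$ and infinite rank, we know of published results only for special families, notably the Borel groups of Bux \cite{bux}.

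The main step, Proposition \ref{central}, shows that the last term of the lower central series acts trivially on the obstruction to type $\FP_m$. The obstruction is then a quotient of an ordinary homology group, where it can be estimated. The geometric tool, in section \ref{moving}, is a variant of the method of Bieri and Renz \cite{br}.

In section \ref{triangular} we determine the finiteness properties of full triangular groups over commutative rings, and deduce the embedding theorem for soluble linear groups. In section \ref{centralisers} we prove the other conjecture of \cite{kmn}: a soluble group of finite Pr\"ufer rank and type $\FP_n$, whose finite subgroups have order at most $s$, is of type Bredon-$\FP_m$ for $m=\lfloor n/sc\rfloor$. We also give a version for centralisers in infinite rank.

\section{Preliminaries on tame modules and resolutions}

\noindent
All modules are left modules, and $G$ acts on normal sections by $a\mapsto gag^{-1}$. Fix a Euclidean norm on $V=Q\otimes\R$. Characters of $Q$ are linear forms on $V$, and we also regard them as characters of $G$. Put $G_\chi=\{g\in G\mid\chi(g)\geq0\}$. We allow $\chi=0$, in which case $G_\chi=G$. For $\chi\neq0$, by definition, $\chi\in\Delta(M)$ if $M$ is not finitely generated over $\Z Q_\chi$, and $[\chi]\in\Sigma^m(G,\Z)$ if $\Z$ is of type $\FP_m$ over $\Z G_\chi$.

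We use the following facts about finitely generated $\Z Q$-modules; see \cite[Prop.~2.1]{bs80}, \cite[Lemma~1.1, Thm.~1.3]{bs81} and \cite[Thm.~B]{br}.
\begin{itemize}
\item[(S1)] We have $\chi\notin\Delta(M)$ if and only if some $\lambda\in\Z Q$ acts as the identity on $M$ and $\chi$ is positive on $\supp\lambda$. In particular $\Delta(M)$ is a closed cone.
\item[(S2)] If $M'\leq M$, then $\Delta(M)=\Delta(M')\cup\Delta(M/M')$.
\item[(S3)] If $\Delta(M)\cap-\Delta(M')=\{0\}$, then $M\otimes M'$ with the diagonal action is finitely generated and $\Delta(M\otimes M')\subseteq\Delta(M)+\Delta(M')$.
\item[(S4)] The module $\Z$ is of type $\FP_\infty$ over $\Z Q_\chi$ for every $\chi$.
\end{itemize}

\begin{lemma}\label{homology}
Let $A$ be a finitely generated $\Z Q$-module, let $j\geq1$, and let $C_j(A)$ be the cokernel of the Pontryagin product $\wedge^jA\to H_j(A,\Z)$.
\begin{itemize}
\item[(i)] If $A$ is $(j-1)$-tame, then $C_j(A)$ is finitely generated and $\Delta(C_j(A))\subseteq(j-1)\Delta(A)$.
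\item[(ii)] If $A$ is $j$-tame, then $H_j(A,\Z)$ is finitely generated and $\Delta(H_j(A,\Z))\subseteq j\Delta(A)$.
\end{itemize}
\end{lemma}

\begin{proof}
As $A$ is noetherian, its torsion subgroup has finite exponent $e$. The K\"unneth formula for the finitely generated subgroups of $A$ shows that $e$ annihilates $C_j(A)$. So for (i) it is enough to treat $C_j(A)/pC_j(A)$ for the primes $p$ dividing $e$. This module embeds in the quotient of $H_j(A,\BF_p)$ by the products of $j$ classes of degree one.

By \cite[V.6.6]{brown}, the algebra $H_*(A,\BF_p)$ is the tensor product of the exterior algebra on $A/pA$ and the divided power algebra on $A[p]=\{a\mid pa=0\}$, placed in degree two. For $p=2$ this decomposition is not natural, but it becomes so on the factors of the filtration by powers of the ideal generated by $H_1$. Hence the quotient above has a finite filtration with factors
$$\wedge^a(A/pA)\otimes\Gamma^b(A[p]),\qquad a+2b=j,\quad b\geq1 .$$
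Each is a section of a tensor product of $a+b\leq j-1$ sections of $A$. Now (i) follows from (S2) and (S3). So does (ii), since $\wedge^jA$ is a quotient of $\otimes^jA$.
\end{proof}

\noindent
Let $\Pi$ be a group with a homomorphism to a Euclidean space $W$. Let $E$ be a complex of free $\Z\Pi$-modules with chosen bases, vanishing in negative degrees. A \emph{cell} is an element $gx$ with $g\in\Pi$ and $x$ a basis element. Its \emph{position} is the image of $g$ in $W$. The \emph{support} of a chain is the set of positions of the cells occurring in it.

A $\Z$-linear map has \emph{range} at most $R$ if it sends each cell to a chain supported within distance $R$ of that cell. For a linear form $\psi$, it has \emph{$\psi$-gain} at least $d$ if it sends each cell at position $u$ to a chain on whose support $\psi\geq\psi(u)+d$. A $\Z\Pi$-linear map has finite range on a free module of finite rank.

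Suppose that $E$ has finite rank in degrees at most $j$. We call $E$ \emph{$\psi$-good through degree $j$} if there is a $\Z\Pi$-linear homotopy $h$ such that
$$f=1-\partial h-h\partial$$
has positive $\psi$-gain in degrees at most $j$. For $j=-1$ the condition is empty. We take $h=0$ above degree $j$. The same $h$ works for all forms near $\psi$. In degrees at most $j$, the homotopy
\begin{equation}\label{iterate}
h^{(n)}=h(1+f+\dots+f^{n-1})
\end{equation}
leads from $1$ to $f^n$. The gain of $f^n$ tends to infinity with $n$, whereas \emph{the gain of $h^{(n)}$ is bounded below by minus the range of $h$, for all $n$}.

If $F$ is a free $\Z G_\chi$-resolution of a $\Z G$-module $M$, then $\widetilde F=\Z G\otimes_{\Z G_\chi}F$ is the union of the complexes $g^{-1}F$, and is a free $\Z G$-resolution of $M$. The subcomplex $g^{-1}F$ is spanned by the cells with $\chi\geq-\chi(g)$. It is again a free $\Z G_\chi$-resolution of $M$.

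The first part of the next lemma is from \cite{br}, and the third is the chain level form of Meinert's inequality for direct products.

\begin{lemma}\label{good}
\begin{itemize}
\item[(i)] Let $\psi\neq0$ and let the $\Z G$-module $M$ be of type $\FP_j$ over $\Z G_\psi$. Then every free $\Z G$-resolution of $M$ of finite rank in degrees at most $j$ is $\psi$-good through degree $j$.
\item[(ii)] If $M$ is a finitely generated $\Z Q$-module and $\psi\notin\Delta(M)$, then every finite type free $\Z Q$-resolution of $M$ is $\psi$-good through all degrees.
\item[(iii)] Let $E_1$ be $\psi_1$-good through degree $i$, and let $E_2$ be $\psi_2$-good through degree $j$, where $i,j\geq-1$. If both have finite rank in degrees at most $k$, and $k\leq i+j+1$, then $E_1\otimes E_2$ is $(\psi_1,\psi_2)$-good through degree $k$ over the product of the two groups.
\end{itemize}
\end{lemma}

\begin{proof}
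(i) Take a free $\Z G_\psi$-resolution $F$ of finite rank in degrees at most $j$. A comparison map $F\to gF$ extends to an endomorphism of $\widetilde F$ of gain at least $\psi(g)$. Compose it with fixed comparison maps from and to the given resolution. For $\psi(g)$ large the composite has positive gain in degrees at most $j$. It lifts the identity of $M$, so it is homotopic to the identity.

(ii) Use multiplication by the element $\lambda$ of (S1).

(iii) Let $f_1,f_2$ be the chain maps defined by the homotopies \eqref{iterate}. In degrees at most $k$ their gains are bounded below independently of $n$. In degrees at most $i$ and $j$, respectively, the gains tend to infinity. A cell of bidegree $(a,b)$ with $a+b\leq i+j+1$ has $a\leq i$ or $b\leq j$. So for large $n$ the map $f_1\otimes f_2$, which is homotopic to the identity, has positive gain.
\end{proof}

\begin{lemma}\label{return}
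Let $u:F\to F'$ be a comparison map between free resolutions of a module over any ring. Suppose that $j\geq1$ and that $F_{j-1}$ has finite rank. Let $\Omega=\partial F_j$, and let $S\subseteq\Omega$ be a subset with $u(S)\subseteq\partial Y$ for a finitely generated submodule $Y$ of $F'_j$. Then $S$ lies in a finitely generated submodule of $\Omega$.
\end{lemma}

\begin{proof}
Choose a comparison map $v:F'\to F$ and a homotopy $h$ from $1$ to $vu$. Then $S\subseteq\partial v(Y)+\partial h(F_{j-1})$.
\end{proof}

\section{Moving chains towards a cone}\label{moving}

\noindent
In the following lemma the chains of top degree need not be movable in every direction. This allows us to handle extensions that do not split, and it is needed for the sharp bound.

\begin{lemma}\label{push}
Let $\Pi$, $W$ and $E$ be as above, with $E$ of finite rank in degrees at most $k$. Let $\CC\subseteq W$ be a closed convex cone, and let $\KK$ be the set of linear forms of norm one that are non-negative on $\CC$. Let $B$ be a non-empty compact convex subset of the unit ball, and put
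$$B_t=tB+\CC\quad(t\geq0),\qquad\beta(\psi)=\min\psi(B).$$
Suppose that $E$ is $\psi$-good through degree $k-1$ for all $\psi\in\KK$, and through degree $k$ for all $\psi\in\KK$ with $\beta(\psi)\leq0$.

Then for every $r\geq0$ there are a number $\rho$ and a finite set $\mathcal X$ of basis elements of $E_{k+1}$ with the following property. Let $w$ be a $k$-chain supported in some $B_t$. Assume that $\partial w=0$, or else that $0\in B$ and $\partial w$ is supported within distance $r$ of $\CC$. Then
$$w=w'+\partial b,$$
where $w'$ is supported within distance $\rho$ of $\CC$, and $b\in\Z\Pi\mathcal X$ is supported within distance $\rho$ of $\bigcup_tB_t$.
\end{lemma}

\begin{proof}
Goodness is an open condition and $\KK$ is compact. So there is $\delta>0$ such that $E$ is $\psi$-good through degree $j(\psi)$, where $j(\psi)=k$ if $\beta(\psi)\leq\delta$ and $j(\psi)=k-1$ otherwise. Finitely many homotopies suffice to witness this, with a uniform positive gain. Let $\mathcal X$ consist of the basis elements of $E_{k+1}$ that occur in their values. Let $L$ bound their ranges, and the range of $\partial$ in degrees at most $k$. Put
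$$L'=(k+1)(2L+1),\qquad\epsilon=(L'+1)/\delta .$$
By \eqref{iterate} we can choose, from a finite list, a homotopy $h_\psi$ for each $\psi\in\KK$ with these two properties in degrees at most $j(\psi)$: its $\psi$-gain is at least $-L$, and the $\psi$-gain of $f_\psi=1-\partial h_\psi-h_\psi\partial$ is at least $2L'+\epsilon+1$.

Let $\sigma$ be a large number, to be fixed below, and let $t\geq\epsilon$. For $u\notin B_t$ let $p(u)$ be the nearest point of $B_t$, and let $\nu(u)$ be the unit vector in the direction of $p(u)-u$. As a linear form, $\nu(u)$ attains its minimum on $B_t$ at $p(u)$. Hence $\nu(u)\in\KK$.

Call a cell of degree $i\leq k$ \emph{outer} if its distance from $B_t$ is at least $\sigma/2+iL$. The cells in the boundary of an outer cell are outer. Define a $\Z$-linear homotopy $H$ by induction on the degree. For an outer cell $e$ of degree $i$, with $\psi=\nu(e)$ and $i\leq j(\psi)$, put
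$$H(e)=h_\psi(e-H\partial e).$$
On all other cells put $H=0$. Let $\Phi=1-\partial H-H\partial$. In degrees at most $k$, the ranges of $H$ and $\Phi$ are bounded by a number $R$ independent of $t$ and $\sigma$. Fix
$$\sigma>\max\{4LR,\ (\epsilon+R)^2,\ 2(kL+R+\epsilon),\ 2r\}.$$

The map $u\mapsto p(u)-u$ is $1$-Lipschitz. So if $e$ is outer and $e'$ occurs in $\partial e$, then $|\nu(e)-\nu(e')|\leq4L/\sigma$. Measuring the gain of $H$ or $\Phi$ on $e'$ by $\nu(e)$ instead of $\nu(e')$ therefore changes it by at most $1$. By induction, $H$ has $\nu(e)$-gain at least $-(i+1)(2L+1)$ on an outer cell $e$ of degree $i$, and
\begin{equation}\label{loss}
e\mapsto e-H\partial e\quad\text{has $\nu(e)$-gain at least $-L'$.}
\end{equation}
If $i\leq j(\psi)$, where $\psi=\nu(e)$, then $\partial(e-H\partial e)=\Phi(\partial e)$ gives
$$\Phi(e)=f_\psi(e-H\partial e)+h_\psi\Phi(\partial e).$$
A second induction shows that $\Phi$ has $\psi$-gain at least $L'+\epsilon+1-i(2L+1)\geq\epsilon+1$ on $e$. If instead $i=k>j(\psi)$, then $\Phi(e)=e-H\partial e$ and $\beta(\psi)>\delta$, and we use \eqref{loss}. Since $|\beta|\leq1$, in both cases the following holds. If $e$ is an outer $k$-cell at position $u$, and $u+v$ lies in the support of $\Phi(e)$, then
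\begin{equation}\label{inward}
\psi(v)+\epsilon\beta(\psi)\geq1,\qquad\psi=\nu(u).
\end{equation}

We claim that $\Phi$ sends each $k$-cell within distance $\sigma$ of $B_t$ to a chain supported within distance $\sigma$ of $B_{t-\epsilon}$. For a cell that is not outer this follows from $\sigma/2+kL+R+\epsilon\leq\sigma$. For an outer cell, write $p(u)=ty+l$ with $y\in B$ and $l\in\CC$, and let $s=|p(u)-u|$. Then $\psi(y)=\beta(\psi)$ and $\sigma/2\leq s\leq\sigma$. The point $p(u)-\epsilon y$ lies in $B_{t-\epsilon}$, and by \eqref{inward}
$$|p(u)-\epsilon y-(u+v)|^2=|s\nu(u)-(\epsilon y+v)|^2\leq s^2-2s+(\epsilon+R)^2\leq s^2 .$$
This proves the claim.

No cell of $\partial w$ is outer, so $w=\Phi(w)+\partial Hw$ and $\partial\Phi(w)=\partial w$. Replace $w$ by $\Phi(w)$ and $t$ by $t-\epsilon$, and repeat until $t<\epsilon$. The lemma follows with $\rho=\sigma+R+\epsilon$.
\end{proof}

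\noindent
From now on $W=V\times V$, and we write positions as $(x,y)$. Given a character $\chi$, which we take to be $0$ or of norm one, we use the cone
$$\CC=\{(v,v)\mid\chi(v)\geq0\}.$$
The corresponding set $\KK=\KK_\chi$ consists of the pairs $(\chi_1,\chi_2)$ of norm one with $\chi_1+\chi_2\in\R_{\geq0}\,\chi$.

\begin{lemma}\label{module}
Let $M$ be a finitely generated $\Z Q$-module, regarded as a $\Z G$-module, and suppose that $\Z$ is of type $\FP_k$ over $\Z G_\chi$. Suppose also that whenever $(\chi_1,\chi_2)\in\KK_\chi$ and $\chi_1\in\Delta(M)$, we have $\chi_2\neq0$ and $\Z$ is of type $\FP_k$ over $\Z G_{\chi_2}$. Then $M$ is of type $\FP_k$ over $\Z G_\chi$.
\end{lemma}

\begin{proof}
If $\chi\neq0$, the pair $(\chi,0)$ shows that $\chi\notin\Delta(M)$. So in any case $M$ is of type $\FP_0$ over $\Z G_\chi$.

Let $X$ be a finite type free $\Z Q$-resolution of $M$. Let $Y$ be a free $\Z G_\chi$-resolution of $\Z$ of finite rank in degrees at most $k$. By Lemma \ref{good}, the $\Z[Q\times G]$-complex $E=X\otimes\widetilde Y$ is $\psi$-good through degree $k$ for all $\psi\in\KK_\chi$. With the diagonal action, each $X\otimes g^{-1}Y$ is a free $\Z G_\chi$-resolution of $M$.

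Suppose that $1\leq j\leq k$ and that $M$ has a free $\Z G_\chi$-resolution $F$ of finite rank in degrees below $j$. Choose a comparison map $u:F\to X\otimes Y$. Then $u(F_{j-1})$ is supported within some distance $r$ of $\CC$. For $z\in\partial F_j$ write $u(z)=\partial w$ with $w\in X\otimes Y$. Apply Lemma \ref{push} in degree $j$, with $B$ the unit ball of $V\times0$. It gives $u(z)=\partial w'$ with $w'$ supported within distance $\rho$ of $\CC$, where $\rho$ is independent of $z$. For a suitable $g$, all such $j$-chains lie in one finitely generated $\Z G_\chi$-submodule of $X\otimes g^{-1}Y$. By Lemma \ref{return}, $\partial F_j$ is finitely generated. Induction on $j$ completes the proof.
\end{proof}

\section{Nilpotent-by-abelian groups of arbitrary rank}

\noindent
Let $G$ be as in \eqref{ext}, with $D$ finitely generated. Put
$$\Delta=\Delta(D),\qquad\Delta^{[k]}=\Delta(A_1)+(k-1)\Delta\quad(k\geq1).$$
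The sets $\Delta^{[k]}$ increase with $k$. Condition $(T_m)$ implies $(T_k)$ for $k\leq m$, and it implies that $D$ is $(m-1)$-tame. We shall prove the following statement.

\begin{theorem}\label{monoid}
Assume $(T_m)$, and let $\chi=0$ or $\chi\notin\Delta^{[m]}$. Then $\Z$ is of type $\FP_m$ over $\Z G_\chi$.
\end{theorem}

\noindent
The proof is by induction on $m$ and, for fixed $m$, on $c$. The case $c=0$ is (S4). The case $m=1$ is well known, and we include the argument.

\begin{lemma}\label{one}
Theorem \ref{monoid} holds for $m=1$.
\end{lemma}

\begin{proof}
Choose generators $q_1,\dots,q_r\in Q_\chi$ of the group $Q$, and let $q$ be their product. If $\chi\neq0$, replace the element $\lambda$ of (S1) for $A_1$ by a power, so that $q^{-1}\supp\lambda\subseteq Q_\chi$. If $\chi=0$, put $\lambda=1$. Since $q^{-1}\lambda$ acts as $q^{-1}$, the module $A_1$ is finitely generated over the monoid generated by the $q_i$ and $q^{-1}\supp\lambda$.

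Lift the generators of this monoid to a finite set $Y\subseteq G_\chi$, and module generators of $A_1$ to a finite set $X\subseteq N$. Let $J$ be the left ideal of $\Z G_\chi$ generated by the elements $g-1$ with $g\in X\cup Y$. The subgroup $N_0=\{n\in N\mid n-1\in J\}$ is closed under conjugation by each $y\in Y$, because
$$yny^{-1}-1=y(n-1)-(yny^{-1}-1)(y-1).$$
So $N_0N'=N$, and $N_0=N$ as $N$ is nilpotent. Thus $J$ contains the kernel of $\Z G_\chi\to\Z Q_\chi$. By (S4), the augmentation ideal of $\Z G_\chi$ is finitely generated.
\end{proof}

\noindent
Now let $m\geq2$ and $c\geq1$, and let $\chi$ be as in Theorem \ref{monoid}. We use the hypotheses through the following observation:
\begin{equation}\label{noantipode}
(\chi_1,\chi_2)\in\KK_\chi,\quad\chi_2\in\Delta^{[j]},\quad1\leq j\leq m\quad\Longrightarrow\quad\chi_1\notin(m-j)\Delta .
\end{equation}
Otherwise a non-negative multiple of $\chi$ would be a sum of one element of $\Delta(A_1)$ and $m-1$ elements of $\Delta$, not all zero.

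By induction there is a free $\Z G_\chi$-resolution $F$ of $\Z$ of finite rank in degrees at most $m-1$. We have to show that
$$\Omega=\partial F_m$$
is finitely generated. Put $A=\gamma_c(N)$. This subgroup is central in $N$, so it is a $\Z Q$-module.

\begin{proposition}\label{central}
There is a finitely generated submodule $\Omega_0$ of $\Omega$ such that $A$ acts trivially on $\Omega/\Omega_0$.
\end{proposition}

\begin{proof}
Let $\Gamma=A\rtimes Q$, and let $I$ be the augmentation ideal of $\Z A$. We regard $I$ as a submodule of $\Z A=\Z[\Gamma/Q]$. The group $\Gamma$ satisfies $(T_{m-1})$. By induction, $\Z$ is of type $\FP_i$ over $\Z\Gamma_\psi$ whenever $1\leq i\leq m-1$ and either $\psi=0$ or $\psi\notin i\Delta$. By (S4), the induced module $\Z A$ is of type $\FP_\infty$ over $\Z\Gamma_\psi$. So in these cases $I$ is of type $\FP_{i-1}$ over $\Z\Gamma_\psi$.

Choose a free $\Z\Gamma$-resolution $\eta:K\to I$ of finite rank in degrees at most $m-2$. By Lemma \ref{good}(i),
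\begin{equation}\label{Kgood}
K\text{ is $\psi$-good through degree $i-1$ if $\psi\notin i\Delta$ and $1\leq i\leq m-1$.}
\end{equation}
The set
$$\Theta=\{\chi_1\mid(\chi_1,\chi_2)\in\KK_\chi\text{ for some }\chi_2\in\Delta(A_1)\}$$
is compact, and by \eqref{noantipode} it misses $(m-1)\Delta$. So finitely many homotopies show that $K$ is $\psi$-good through degree $m-2$ for all $\psi\in\Theta$. Discard all terms of $K$ above degree $m-1$, and all basis elements of $K_{m-1}$ that do not occur in the values of these homotopies. Now $K$ has finite rank in every degree. It is still good through degree $m-2$ for $\psi\in\Theta$, and \eqref{Kgood} still holds for $i\leq m-2$.

Consider the $\Z[\Gamma\times G]$-complex $E=K\otimes\widetilde F$, and let $\psi=(\chi_1,\chi_2)\in\KK_\chi$. We claim that
\begin{equation}\label{Egood}
E\text{ is $\psi$-good through degree }\begin{cases}m-1&\text{if }\chi_2\neq0,\\ m-2&\text{if }\chi_2=0.\end{cases}
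\end{equation}
Suppose first that $\chi_2\in\Delta(A_1)$. Then $\chi_1\in\Theta$, so $K$ is $\chi_1$-good through degree $m-2$. If $\chi_2\neq0$, then $\widetilde F$ is $\chi_2$-good through degree $0$ by Lemma \ref{good}(i). So Lemma \ref{good}(iii) gives the claim in this case.

Suppose next that $\chi_2\notin\Delta(A_1)$. Let $j\leq m-1$ be maximal with $\chi_2\notin\Delta^{[j]}$, so that $j\geq1$. By induction and Lemma \ref{good}(i), $\widetilde F$ is $\chi_2$-good through degree $j$. If $j=m-1$ this is enough. Otherwise $\chi_2\in\Delta^{[j+1]}$, and \eqref{noantipode} gives $\chi_1\notin(m-1-j)\Delta$. By \eqref{Kgood}, $K$ is $\chi_1$-good through degree $m-2-j$. Lemma \ref{good}(iii) again gives \eqref{Egood}.

We now choose the set $B$ of Lemma \ref{push}. Let $a\in A$ and $z\in\Omega$. For any $\kappa\in K_0$ with $\eta(\kappa)=a-1$, the chain $\kappa\otimes z$ is an $(m-1)$-cycle of $E$.

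If $\chi=0$, let $B$ be the unit ball of $V\times0$. Then $\kappa\otimes z$ is supported in some $B_t$, and no point of $\KK_\chi$ has $\chi_2=0$.

If $\chi\neq0$, then $\chi\in\Theta$. So there is an endomorphism $f$ of $K_0$ with $\eta f=\eta$, of $\chi$-gain at least $\delta_0>0$ and range at most $R_0$, where $\delta_0\leq R_0$. Put
$$B=\{(x,0)\mid |x|\leq1,\ \chi(x)\geq\delta_0/4R_0\}.$$
Recall that $\chi\geq0$ on the support of $z$. Writing $(x,y)=(x-y,0)+(y,y)$, we see that for large $n$ the cycle $f^n(\kappa)\otimes z$ is supported in $B_t$ with $t=2nR_0$. We replace $\kappa$ by $f^n(\kappa)$. The only point of $\KK_\chi$ with $\chi_2=0$ is $(\chi,0)$, and $\beta$ is positive there.

In both cases $B$ is independent of $a$ and $z$, and Lemma \ref{push} applies with $k=m-1$. We obtain
\begin{equation}\label{decomp}
\kappa\otimes z=w'+\partial b .
\end{equation}
Here $w'$ is a cycle supported within distance $\rho$ of $\CC$, and $b$ involves only a fixed finite set of basis elements. As $\chi(y)\geq0$ on every $B_t$, we have $\chi(y)\geq-\rho$ on the supports of $w'$ and $b$. Choose $g\in G$ with $\chi(g)\geq\rho$, or $g=1$ if $\chi=0$. Then $w'$ and $b$ lie in $K\otimes g^{-1}F$.

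Let $P\leq\Gamma\times G$ be the fibre product over $Q$. Since $A$ is central in $N$, the map
$$\mu:P\to G,\qquad\mu(a'q,g')=a'g'\qquad(a'\in A,\ q=g'N),$$
is a homomorphism. Define a chain map $\alpha:K\otimes g^{-1}F\to g^{-1}F$ by $\alpha(\kappa'\otimes e)=\eta(\kappa')e$ for $\kappa'\in K_0$, and by zero on $K_i\otimes g^{-1}F$ for $i>0$. It is $\Z P_\chi$-linear when $P_\chi$ acts on $g^{-1}F$ through $\mu$. Its composite with the augmentation is zero.

Let $L$ bound the range of $\partial$ on $E$ in degrees at most $m-1$. Let $E^0\subseteq K\otimes g^{-1}F$ be spanned, in each degree $i\leq m-1$, by the cells with
$$|x-y|\leq2\rho+2(m-1-i)L .$$
This is a subcomplex containing $w'$, and it consists of finitely generated free $\Z P_\chi$-modules. Since $g^{-1}F$ is a resolution of $\Z$, the restriction of $\alpha$ to $E^0$ has a $\Z P_\chi$-linear null-homotopy $s$. Applying $\alpha$ to \eqref{decomp} gives
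$$(a-1)z=\partial\big(s(w')+\alpha(b)\big).$$
Both $s(w')$ and $\alpha(b)$ lie in a finitely generated $\Z G_\chi$-submodule of $g^{-1}F_m$ that is independent of $a$ and $z$. Now apply Lemma \ref{return} to the inclusion $F\to g^{-1}F$ and the set of all elements $(a-1)z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{monoid}]
Put $\overline G=G/A$. This group satisfies $(T_m)$ and its nilpotent part has smaller class, so the theorem holds for it. The complex $C=\Z\otimes_{\Z A}F$ consists of free $\Z\overline G_\chi$-modules, of finite rank in degrees at most $m-1$. Its homology is $H_*(A,\Z)$, on which $N$ acts trivially.

We first check that $H_j(A,\Z)$ is of type $\FP_{m-j}$ over $\Z\overline G_\chi$ for $0\leq j\leq m-1$. For $j=0$ this is the theorem for $\overline G$. For $j\geq1$, Lemma \ref{homology}(ii) shows that $H_j(A,\Z)$ is a finitely generated $\Z Q$-module with cone contained in $j\Delta$. If $(\chi_1,\chi_2)\in\KK_\chi$ and $\chi_1\in j\Delta$, then $\chi_2\notin\Delta^{[m-j]}$ by \eqref{noantipode}. So $\chi_2\neq0$ and $\Z$ is of type $\FP_{m-j}$ over $\Z\overline G_{\chi_2}$. Lemma \ref{module} now applies.

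Let $Z_j$ denote the cycles in $C_j$. The exact sequences
$$0\to Z_j\to C_j\to\partial C_j\to0,\qquad0\to\partial C_{j+1}\to Z_j\to H_j(A,\Z)\to0$$
show inductively that $\partial C_{j+1}$ is of type $\FP_{m-1-j}$ for $0\leq j\leq m-1$. In particular $\partial C_m$ is finitely generated. The coinvariants $\Omega_A=C_m/\partial C_{m+1}$ fit into an exact sequence
$$0\to H_m(A,\Z)\to\Omega_A\to\partial C_m\to0 .$$
By Proposition \ref{central}, $\Omega/\Omega_0$ is a quotient of $\Omega_A$. After adding finitely many generators to $\Omega_0$, we therefore have an epimorphism
$$\pi:H_m(A,\Z)\to\Omega/\Omega_0 .$$

If $c=1$, then $A$ is $m$-tame and $\Delta^{[m]}=m\Delta(A)$. By Lemma \ref{homology}(ii), $H_m(A,\Z)$ is finitely generated over $\Z Q_\chi$. Hence $\Omega$ is finitely generated.

Let $c\geq2$. The epimorphism $\pi$ shows that $N$ acts trivially on $\Omega/\Omega_0$. So $\pi$ factors through $\Omega_N$, and hence through the natural map
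$$H_m(A,\Z)\to H_m(N,\Z)\subseteq\Omega_N .$$
Since $A$ is central in $N$, the map $H_*(A,\Z)\to H_*(N,\Z)$ is a map of modules over the Pontryagin ring $H_*(A,\Z)$. It is zero in degree one, because $A\leq N'$. So it annihilates the image of $\wedge^mA$, and $\Omega/\Omega_0$ is a quotient of $C_m(A)$. By Lemma \ref{homology}(i), this is a finitely generated $\Z Q$-module with cone contained in $(m-1)\Delta\subseteq\Delta^{[m]}$. Thus it is finitely generated over $\Z Q_\chi$, and again $\Omega$ is finitely generated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Theorem \ref{monoid} gives type $\FP_m$ and the statement about $\Sigma^m$. For $m\geq2$ the group $G$ is finitely presented by Theorem \ref{groves}, so it is of type $\F_m$.

In case (i) of the corollary, $(T_m)$ is immediate. In case (ii) we may assume $m\geq2$, since for $m=1$ the hypothesis implies that $G$ is finitely generated. Each $A_i$ is a quotient of $\otimes^iA_1$. By (S2) and (S3), $D$ is finitely generated and $\Delta(D)\subseteq c\,\Delta(A_1)$. A failure of $(T_m)$ would give $(m-1)c+1$ elements of $\Delta(A_1)$, not all zero, with sum zero.
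\end{proof}

\section{Examples and linear groups}

\subsection{An example of finite Pr\"ufer rank}\label{sharp}

Let $m\geq2$ and $c\geq1$, and put
$$u=(m-1)(c-1)+1,\qquad k=u+(m-1)=(m-1)c+1 .$$
Let $\ell=(c+1)!$ and $\Lambda=\Z[1/\ell]$. Let $M$ be the free module on $y_1,\dots,y_{m-1}$ over the ring $\Lambda[\xi_1,\dots,\xi_u]/(\xi_1,\dots,\xi_u)^c$. Let $X$ be the free $\Lambda$-module on $x_1,\dots,x_u$, and let $\sum a_ix_i$ act on $M$ as $\exp(\sum a_i\xi_i)$. Then $N=M\rtimes X$ is nilpotent of class $c$, and $N/N'\cong\Lambda^k$.

The group $\Z^k$ acts on $N$. The element $(n_1,\dots,n_k)$ multiplies $x_i$ and $\xi_i$ by $\ell^{n_i}$, and $y_j$ by $\ell^{n_{u+j}}$. Let $Q\leq\Z^k$ be defined by $n_1+\dots+n_k=0$, and put $G=N\rtimes Q$.

\begin{proposition}
The $\Z Q$-module $N/N'$ is finitely generated and $(m-1)c$-tame, but $G$ is not of type $\FP_m$.
\end{proposition}

\begin{proof}
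Each summand $\Lambda$ of $N/N'$ is a cyclic $\Z Q$-module. The cone $\Delta(N/N')$ is the union of the $k$ rays spanned by the coordinate functions $n_i$. Up to scalars, the only linear relation between these is that their sum is zero. So $N/N'$ is $(k-1)$-tame.

If $G$ were of type $\FP_m$, then $H_m(N,\Z)$ would be finitely generated over the noetherian ring $\Z Q$. The rational homology of $N$ is naturally that of its Mal'cev Lie algebra $\mathfrak n$; see \cite{pickel}, and pass to a direct limit. This algebra has a basis consisting of the $x_i$ and the monomials in $M$, and $x_i$ acts on the monomials as $\xi_i$.

For $S\subseteq\{1,\dots,u\}$ write $\xi^S=\prod_{i\in S}\xi_i$. Define an $m$-cochain $\omega$ by giving it the value $1$ on
\begin{equation}\label{wedge}
x_i\wedge\xi^{S_1}y_1\wedge\dots\wedge\xi^{S_{m-1}}y_{m-1}
\end{equation}
whenever $\{i\},S_1,\dots,S_{m-1}$ partition $\{1,\dots,u\}$ and every $S_j$ has $c-1$ elements. On all other basic wedges let $\omega$ vanish.

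The only boundaries on which $\omega$ could be non-zero are those of wedges $x_i\wedge x_j\wedge w$, where $w$ is a wedge of $m-1$ monomials. Such a boundary is $\pm(x_j\wedge\xi_iw-x_i\wedge\xi_jw)$, with $\xi_i$ and $\xi_j$ acting as derivations. The two terms have the same value under $\omega$. Indeed, both values are zero unless $w$ involves each $y$ once and each $\xi$ other than $\xi_i,\xi_j$ once. In that case just one factor of $w$ has degree $c-2$, and only this factor contributes. So $\omega$ is a cocycle. The wedges \eqref{wedge} are cycles, as all their factors but the first are central. Hence $\omega$ defines a non-zero homomorphism $H_m(N,\Z)\to\BQ$.

The element $(n_1,\dots,n_k)\in\Z^k$ multiplies this homomorphism by $\ell^{\pm(n_1+\dots+n_k)}$. So the homomorphism is $Q$-invariant, and its image is closed under division by $\ell$. Thus $H_m(N,\Z)$ has a quotient with trivial $Q$-action that is not a finitely generated group.
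\end{proof}

\subsection{Triangular groups}\label{triangular}

Let $R$ be a commutative ring and $U$ a finitely generated subgroup of $R^\times$. Write $B_d(R,U)$ for the group of upper triangular $d\times d$ matrices over $R$ with diagonal entries in $U$. For rings of $S$-integers in function fields, the finiteness properties of Borel groups were found by Bux \cite{bux}. For upper bounds over general rings see Santos Rego \cite{santos}.

\begin{theorem}\label{borel}
Let $d\geq2$ and $m\geq1$. Then $B_d(R,U)$ is of type $\F_m$ if and only if it is of type $\FP_m$, and this holds if and only if $R$ is a finitely generated $m$-tame $\Z U$-module.
\end{theorem}

\begin{proof}
The group $R\rtimes U$ is a retract of $B_d(R,U)$. A split metabelian group of type $\FP_m$ has a finitely generated $m$-tame module, by the theorem of Noskov and Kochloukova \cite{noskov,koch}. This shows that the last condition is necessary.

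Conversely, take $Q=U^d$ and let $N$ be the unitriangular group. Then $D$ is a direct sum of copies of $R$ indexed by the pairs $i<j$, on which $(u_1,\dots,u_d)$ acts as $u_i/u_j$. So the elements of $\Delta(D)$ are the characters $\chi(u_i)-\chi(u_j)$ with $i<j$ and $\chi\in\Delta(R)$. Suppose that at most $m$ non-zero characters of this form sum to zero. Let $i$ be the least index that occurs, and restrict to the $i$th factor of $U^d$. We obtain a non-empty vanishing sum of at most $m$ non-zero elements of $\Delta(R)$, a contradiction. Now apply Corollary \ref{cor}(i).
\end{proof}

\noindent
The next result is due to Thomson \cite{thomson} for $m=2$. For embeddings of metabelian groups in metabelian groups of type $\FP_m$, see Kochloukova and da Silva \cite{kds}. Improving tameness by localisation goes back to Baumslag and Remeslennikov; see also Bogley and Harlander \cite{bogley}.

\begin{theorem}
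For every $m\geq1$, every finitely generated soluble linear group embeds in a soluble linear group of type $\F_m$.
\end{theorem}

\begin{proof}
By the Lie--Kolchin--Mal'cev theorem, such a group $G$ has a normal subgroup $G_0$ of finite index that is triangular over an extension field. Since $G$ embeds in $G_0\wr(G/G_0)$, it is enough to treat $G_0$. Its entries lie in a finitely generated domain $R$.

By Noether normalisation we may assume, after inverting an integer $e$, that $R$ is a finite module over a polynomial subring $R_0=\Z[1/e][x_1,\dots,x_r]$. In characteristic $p$ we take $e=1$ and $R_0=\BF_p[x_1,\dots,x_r]$. Define monic integer polynomials by
$$f_0(x)=x,\qquad f_j=1+f_0\cdots f_{j-1}\quad(1\leq j\leq m).$$
Invert all the $f_j(x_i)$ in $R$ and $R_0$, obtaining rings $R'$ and $R_0'$. Let $U$ be generated by $e$, the $f_j(x_i)$, and the diagonal entries of generators of $G_0$. Then $G_0\leq B_d(R',U)$ for some $d\geq2$, and $R'$ is a finitely generated $\Z U$-module. By Theorem \ref{borel} it remains to show that it is $m$-tame.

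Let $S$ be the subring generated by $U$. It is integral over $R_0'$. By \cite[Thm.~8.1]{bg84}, every element of $\Delta(R')$ is the restriction to $U$ of a valuation $v:S\to\R\cup\{\infty\}$ that is non-negative on $\Z$. Suppose that $v_1+\dots+v_m$ vanishes on $U$. Then $v_k(e)=0$ for all $k$.

Fix $i$. If $v_k(x_i)<0$, then $v_k$ is negative on every $f_j(x_i)$. Otherwise it is non-negative on all of them, and positive on at most one, as the $f_j$ are pairwise comaximal. So there is a $j$ such that no $v_k$ is positive on $f_j(x_i)$. The sum being zero, all $v_k$ vanish on this element, and hence $v_k(x_i)\geq0$ for all $k$. Then all the values $v_k(f_j(x_i))$ are non-negative, and so they are all zero.

Thus each $v_k$ is non-negative on $R_0'$, and hence on $S$. It therefore vanishes on $U$.
\end{proof}

\section{Centralisers of finite subgroups}\label{centralisers}

\noindent
The deduction of the finite rank case below from Corollary \ref{cor}(i) was foreseen in \cite[\S5]{kmn}, and we follow the argument given there.

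\begin{theorem}\label{cent}
Let $G$ be as in \eqref{ext}, with $c\geq1$, and suppose that $A_1$ is finitely generated and $n$-tame. Let $H$ be a group of order $s$ that acts on $G$ and leaves $N$ invariant. Assume that $A_1/sA_1$ is finite, or that $N$ has an $H$-invariant complement in $G$. Then $C_G(H)$ is of type $\F_m$ for $m=\lfloor n/sc\rfloor$.
\end{theorem}

\begin{proof}
We may assume $m\geq1$. Then $n\geq c$, so every $A_i$ is a finitely generated $\Z Q$-module. Let $Q_0$ be the image of $C_G(H)$ in $C_Q(H)$. We first show that it has finite index. This is clear if there is an invariant complement.

If $A_1/sA_1$ is finite, then so is each $A_i/sA_i$. The submodule of $A_i$ annihilated by $s$ is then also finite, since it is finitely generated and its support lies in that of $A_i/sA_i$. So multiplication by $s$ has finite kernel on $H^1(H,A_i)$. This map is zero, so $H^1(H,A_i)$ is finite. By induction along the lower central series, $H^1(H,N)$ is finite. The cosets of $Q_0$ in $C_Q(H)$ inject into this set, so the index is finite.

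The proof of \cite[Lemma~3.1]{kmn}, which makes no assumption on rank, shows that $A_1$ is finitely generated and $\lfloor n/s\rfloor$-tame over $C_Q(H)$. So it is finitely generated and $mc$-tame over $Q_0$. Each lower central factor of $C_N(H)$ has a finite filtration by $\Z Q_0$-sections of the modules $\otimes^iA_1$ with $i\leq c$. By (S2) and (S3), the direct sum of these factors is finitely generated over $\Z Q_0$. Its cone lies in $c\,\Delta(A_1)$, computed over $Q_0$, and so it is $m$-tame. Apply Corollary \ref{cor}(i) to the extension
$$1\to C_N(H)\to C_G(H)\to Q_0\to1 .\qedhere$$
\end{proof}

\noindent
The assumption on $H$ cannot be dropped. The groups $A\rtimes Q$ of \cite[\S4.1]{kmn} have $A$ of exponent $p$ and, for fixed $p$, are as tame as we please. A non-trivial element of $A$ has order $p$, and its centraliser is $A$, which is not finitely generated.

Finally, let $G$ be a finitely generated soluble group of finite Pr\"ufer rank. It has a characteristic subgroup $G_1$ of finite index whose commutator subgroup $N$ is nilpotent, of class at most $c$ say, with $c\geq1$. The following result confirms \cite[Conj.~5.1]{kmn}, which was proved there for metabelian $G_1$ and for $m\leq2$.

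\begin{corollary}
Let $G$ be a soluble group of finite Pr\"ufer rank and of type $\FP_n$, with $n\geq1$, whose finite subgroups have order at most $s$. Put $m=\lfloor n/sc\rfloor$. Then the centraliser of every finite subgroup of $G$ is of type $\F_m$, and $G$ is of type Bredon-$\FP_m$.
\end{corollary}

\begin{proof}
By {\AA}berg's theorem \cite[IV.2.2]{aberg}, $A_1=N/N'$ is an $n$-tame module over $G_1/N$. Let $H\leq G$ be finite. The group $A_1/|H|A_1$ has finite rank and finite exponent, so it is finite. By Theorem \ref{cent}, $C_{G_1}(H)$ is of type $\F_m$, and it has finite index in $C_G(H)$.

As the orders of its finite subgroups are bounded, $G$ has only finitely many conjugacy classes of them; see the proof of \cite[Prop.~3.4]{kmn}. By \cite[Lemma~3.1]{kmn2}, this property together with type $\FP_m$ for the centralisers is equivalent to type Bredon-$\FP_m$.
\end{proof}

\end{document}
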